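\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Homeo}{\mathrm{Homeo}}


\title[Glasner's problem]{A solution to Glasner's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a non-trivial monothetic Polish group that is minimally almost periodic and acts freely on a compact metrizable space. Such a group is not extremely amenable, so this solves Glasner's problem. The construction also answers Katznelson's question in the negative: some set of Bohr recurrence has a Cayley graph of chromatic number four, which is the least possible value.
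\end{abstract}

\maketitle

\section{Introduction}

Glasner's problem, raised in \cite{Gla98}, is to decide whether a monothetic Polish group can be minimally almost periodic without being extremely amenable. (A topological group is \emph{monothetic} if one of its cyclic subgroups is dense. It is \emph{minimally almost periodic} if all its continuous homomorphisms to compact groups are trivial, which in the abelian case means that it has no non-trivial continuous character. It is \emph{extremely amenable} if each of its \emph{flows}, that is, each of its continuous actions on a non-empty compact Hausdorff space, has a fixed point.) The problem has remained open even for arbitrary abelian topological groups; see \cite{Pes07} for its history. The purpose of this paper is to solve it.

\begin{thm}
\label{th:main}
There is a non-trivial, monothetic, minimally almost periodic Polish group that acts freely and minimally on a compact metrizable space. In particular, this group is not extremely amenable.
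\end{thm}

Earlier work identified classes of groups in which no such example exists. Following Farah and Solecki \cite{FS08}, Sabok \cite{Sab12} proved that abelian $L_0$ groups over diffuse submeasures are extremely amenable. A general criterion was given by Nguyen Van Th\'e, on the basis of \cite{MNT16} and \cite{BMT17}. To state it, write $M(G)$, $\Pi(G)$ and $B(G)$ for the universal minimal flow, the universal minimal proximal flow and the Bohr compactification of $G$. The group $G$ is \emph{strongly amenable} if $\Pi(G)$ is a point, as is the case for all abelian groups \cite[II.3.4]{Gla76}.

\begin{thm}[\cite{NVT17}]
\label{th:NVT}
A strongly amenable, minimally almost periodic Polish group whose universal minimal flow is metrizable is extremely amenable.
\end{thm}

The structure theorem of Basso and Zucker \cite{BZ24} gives the same conclusion when $M(G)$ merely has a comeager orbit. Theorem \ref{th:main} shows that some hypothesis of this kind is needed, even for monothetic groups.

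Our group is obtained by composing self-maps of a fixed sphere. Throughout, $\T=\R/\Z$, characters are continuous homomorphisms to $\T$, and $e(\theta)=e^{2\pi i\theta}$. We write $|\cdot|$ for Euclidean norms, and $\|\cdot\|$ for the Euclidean distance to $0$ in $\T$ or in $\T^3$. We fix an irrational $\beta\in\T$ with $|e(\beta)-1|>1$.

\begin{thm}
\label{th:sphere}
There is an integer $D\geq 1$ with the following property. Let $Y$ be the unit sphere of $\C^{2D}$, and let $R:Y\to Y$ be the multiplication by $e(\beta)$. For every $\eps>0$, there are a continuous map $h:Y\to Y$ and a finite set $S\subset\Z$ such that:
\begin{enumerate}[\rm(i)]
\item $|h(Ry)-Rh(y)|\leq\eps$ for all $y\in Y$;
\item $|h(R^sy)-h(y)|\leq\eps$ for all $y\in Y$ and $s\in S$;
\item if $\theta\in\T$ satisfies $\|s\theta\|\leq 1/4$ for all $s\in S$, then $\|\theta\|<\eps$.
\end{enumerate}
\end{thm}

Since $D$ does not depend on $\eps$, this statement can be iterated, and Theorem \ref{th:main} follows quickly.

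\begin{proof}[Proof of Theorem \ref{th:main}]
Fix any $0<\eps_0<1/4$. We construct continuous maps $F_n:Y\to Y$ and finite sets $S_n\subset\Z$ such that, for all $y\in Y$, $1\leq i\leq n$ and $s\in S_i$,
\begin{equation}
\label{eq:ind}
|F_n(Ry)-RF_n(y)|<\eps_0\qquad\text{and}\qquad |F_n(R^sy)-F_n(y)|<1/i .
\end{equation}
Let $F_0$ be the identity. Given $F_{n-1}$, apply Theorem \ref{th:sphere} with a small $\eps\leq 1/n$, and set $F_n=F_{n-1}\circ h$ and $S_n=S$. As $R$ is an isometry, (i) gives $|h(R^sy)-R^sh(y)|\leq|s|\eps$ for all $s\in\Z$. The inequalities already known for $F_{n-1}$ involve finitely many integers $s$, and by compactness they hold with a uniform margin. Applying them at $h(y)$ and using the uniform continuity of $F_{n-1}$, we see that they hold for $F_n$ if $\eps$ is small enough. The new inequalities, for $s\in S_n$, follow from (ii) and the uniform continuity of $F_{n-1}$.

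Consider the closed shift-invariant set of all $x\in Y^{\Z}$ such that
\begin{equation}
\label{eq:X}
|x_{t+1}-Rx_t|\leq\eps_0\qquad\text{and}\qquad|x_{t+s}-x_t|\leq 1/i
\end{equation}
for all $t\in\Z$, $i\geq1$ and $s\in S_i$. It is non-empty by compactness, because the sequences $(F_n(R^ty))_{t\in\Z}$ satisfy \eqref{eq:X} for $i\leq n$. Let $X$ be a minimal subset, and let $\sigma$ be the shift on $X$, given by $(\sigma x)_t=x_{t+1}$. Since $|Ry-y|>1$ on $Y$, the map $\sigma$ has no fixed point.

Let $G$ be the closure of $\{\sigma^s:s\in\Z\}$ in the Polish group $\Homeo(X)$, equipped with the topology of uniform convergence. Then $G$ is non-trivial, monothetic and Polish, and $X$ is a minimal $G$-flow. As $G$ is abelian, the set of fixed points of any element of $G$ is closed and invariant, so the action is free.

Finally, let $\chi$ be a character of $G$ and let $\theta=\chi(\sigma)$. By \eqref{eq:X}, every neighborhood of the identity contains $\{\sigma^s:s\in S_i\}$ for all large $i$. Hence, for all large $i$, we have $\|s\theta\|\leq1/4$ for every $s\in S_i$, and (iii) gives $\|\theta\|<1/i$. Thus $\theta=0$, and $\chi$ is trivial.
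\end{proof}

Section \ref{section:Proof} contains the proof of Theorem \ref{th:sphere}, which uses only textbook results, followed by comments on its ingredients. Section \ref{section:Applications} draws consequences for Katznelson's question on recurrence and for a question from \cite{NVT17}. Two remaining questions are stated in Section \ref{section:Questions}.

\section{About Theorem \ref{th:sphere}}
\label{section:Proof}

\subsection{Proof of Theorem \ref{th:sphere}}

The heart of the proof is Proposition \ref{p:torus}. It provides maps from tori to a fixed sphere whose almost periods are not accounted for by characters, and it rests on Lemmas \ref{l:slow} and \ref{l:indep}. Lemma \ref{l:clocks} then turns these maps into self-maps of $Y$. We will use several times the following fact: for $\theta\in\T$,
\begin{equation}
\label{eq:small}
\text{if $\|j\theta\|\leq 1/4$ for $j=1,\dots,n$, then $\|\theta\|\leq 1/(4n)$.}
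\end{equation}
Indeed, the hypothesis gives $\|j\theta\|=j\|\theta\|$ by induction on $j\leq n$.

The first lemma produces a bounded number of real functions on a torus which hardly depend on any single coordinate, but have no common critical point along a certain action of $\R^3$.

\begin{lemma}
\label{l:slow}
There are an integer $\kappa$ and a constant $C$ with the following property. For every $\delta>0$, there are an integer $N$, a continuous homomorphism $\rho:\R^3\to\T^N$, and continuous maps $u_j:\T^N\to\R$ and $w_j:\T^N\to\R^3$, $1\leq j\leq\kappa$, such that for all $x\in\T^N$, $t\in\R^3$ and $j\leq \kappa$:
\begin{enumerate}[\rm(a)]
\item $|u_j(x+\rho(t))-u_j(x)-w_j(x)\cdot t|\leq C|t|^2$ and $|w_j(x+\rho(t))-w_j(x)|\leq C|t|$;
\item $1/4\leq\max(|w_1(x)|,\dots,|w_\kappa(x)|)\leq1$;
\item if $x'$ differs from $x$ in only one coordinate, then $|u_j(x')-u_j(x)|\leq\delta$ and $|w_j(x')-w_j(x)|\leq\delta$.
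\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth probability density $k$ supported in the unit ball of $\R^3$, and let $C=\int|\nabla k|$. Fix a finite set $\Omega\subset\R^3$ such that every point of the closed ball of radius $4$ is within $1/(4C)$ of $\Omega$, and let $\kappa$ be twice the cardinality of $\Omega$.

Let $n$ be a large integer, $N=n^3$ and $\ell=200n$. Index the coordinates of $\T^N$ by $\xi\in\{1,\dots,n\}^3$, and define
$$\rho(t)_\xi=\frac{\xi\cdot t}{\ell}\bmod 1,\qquad \Phi(x)=\sum_\xi\cos(2\pi x_\xi).$$
For \emph{every} $x$, the function $t\mapsto\Phi(x+\rho(t))$ is an $\ell\Z^3$-periodic trigonometric polynomial, of degree $n$ in each variable, with mean $0$ and mean square $N/2$. Let $m(x)$ and $M(x)$ be its minimum and its maximum. The functions $m$ and $M$ are continuous and invariant under $\rho(\R^3)$, and $M-m\geq\sqrt{N/2}$. Set
$$H_0=\frac{\Phi-m}{M-m},\qquad H_1=1-H_0 .$$
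Both functions take values in $[0,1]$ and have the following three properties.
\begin{itemize}
\item For every $x$, there is $t$ with $|t|\leq\ell$ and $H_i(x+\rho(t))=0$. This follows from periodicity.
\item $|H_i(x+\rho(t))-H_i(x)|\leq|t|/16$. Indeed, by Bernstein's inequality, each partial derivative of $t\mapsto H_i(x+\rho(t))$ is bounded by $2\pi n/\ell$, and $2\sqrt3\,\pi/200<1/16$.
\item Changing one coordinate of $x$ changes $H_i(x)$ by at most $12/\sqrt N$. Indeed, it changes each of $\Phi$, $m$ and $M$ by at most $2$, hence $H_i$ by at most $8/\sqrt{N/2}$.
\end{itemize}

Now define
$$d_i(x)=\min_{t\in\R^3}\big(4\ell\,H_i(x+\rho(t))+|t|\big).$$
By the first property, $0\leq d_i\leq\ell$ and the minimum can be restricted to $|t|\leq\ell$, so $d_i$ is continuous. The triangle inequality gives $|d_i(x+\rho(t))-d_i(x)|\leq|t|$. By the third property, changing one coordinate of $x$ changes $d_i(x)$ by at most
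\begin{equation}
\label{eq:key}
48\,\ell/\sqrt N=9600/\sqrt n .
\end{equation}
We smooth $d_i$ by setting
$$V_i(x)=\int d_i(x-\rho(t))\,k(t)\,dt,\qquad W_i(x)=\int d_i(x-\rho(t))\,\nabla k(t)\,dt .$$
The function $t\mapsto V_i(x+\rho(t))$ is smooth and $1$-Lipschitz, and its gradient at $t$ is $W_i(x+\rho(t))$. We have $|V_i-d_i|\leq1$, $|W_i|\leq1$ and $|W_i(x+\rho(t))-W_i(x)|\leq C|t|$. Let the pairs $(u_j,w_j)$ be the $\kappa$ pairs
$$\big(V_i(\,\cdot+\rho(\omega)),\ W_i(\,\cdot+\rho(\omega))\big),\qquad i\in\{0,1\},\ \omega\in\Omega .$$
Then (a) and the upper bound in (b) hold. By \eqref{eq:key}, so does (c) if $n$ is large enough.

It remains to prove the lower bound in (b). Given $x$, choose $i$ with $H_i(x)\geq1/2$, and let $t^*$ realize the minimum that defines $d_i(x)$. Since $d_i(x)\leq\ell$, we have $H_i(x+\rho(t^*))\leq1/4$, so $|t^*|\geq4$ by the second property. Let $t'=4t^*/|t^*|$. Then
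$$d_i(x+\rho(t'))\leq 4\ell\,H_i(x+\rho(t^*))+|t^*-t'|=d_i(x)-4,$$
and therefore $V_i(x+\rho(t'))\leq V_i(x)-2$. By the mean value theorem, $|W_i(x+\rho(t))|\geq1/2$ for some $t$ with $|t|\leq4$. If $\omega\in\Omega$ is within $1/(4C)$ of $t$, then $|W_i(x+\rho(\omega))|\geq1/4$.
\end{proof}

We have no control on the directions of the gradients $w_j(x)$. The next lemma will let us handle all directions at once. A \emph{subtorus} is a closed connected subgroup. A set $E\subset\T^3$ is \emph{independent} if a relation $\sum m_i\eta_i=0$, with distinct $\eta_i\in E$ and $m_i\in\Z$, forces all the $m_i$ to be $0$.

\begin{lemma}
\label{l:indep}
There is a compact independent set $E\subset\T^3$ that meets every non-trivial subtorus of $\T^3$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the countable set of non-trivial subtori, and let $d$ be the Hausdorff distance. For $K\in\mathcal K\smallsetminus\{\T^3\}$, let $\Delta(K)$ be the infimum of $d(K,K')$ over the subtori $K'\supsetneq K$.

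We claim that $\Delta(K_n)\to0$ whenever the $K_n$ are pairwise distinct. Passing to subsequences, we may assume that $K_n$ converges for $d$ to a compact set $K$, which is then a subtorus. The images of the $K_n$ in the torus $\T^3/K$ are subgroups that shrink to $\{0\}$, so they are eventually trivial. Hence $K_n\subsetneq K$ for large $n$, and $\Delta(K_n)\leq d(K_n,K)\to0$.

Choose numbers $\Delta'(K)>\Delta(K)$ that still tend to $0$ along every sequence of distinct subtori. For each $K\in\mathcal K\smallsetminus\{\T^3\}$, choose a subtorus $K^+\supsetneq K$ with $d(K,K^+)<\Delta'(K)$. As $\dim K^+>\dim K$, we can enumerate $\mathcal K$ so that $K^+$ always comes before $K$. Along this enumeration, choose $\eta_K\in K$ so that:
\begin{itemize}
\item $\|\eta_K-\eta_{K^+}\|<\Delta'(K)$ if $K\neq\T^3$;
\item for no integer $m\neq0$ does $m\eta_K$ lie in the group generated by the points already chosen.
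\end{itemize}
This is possible because the first condition defines a non-empty open subset of $K$, while the second one excludes only countably many points. The set $E=\{\eta_K:K\in\mathcal K\}$ is independent and meets every $K\in\mathcal K$.

To see that $E$ is compact, we show by downward induction on $q$ that every sequence $(\eta_{K_n})$ with $\dim K_n\geq q$ has a subsequence converging in $E$. This is clear if $(K_n)$ has a constant subsequence, in particular if $q=3$. Otherwise, we may assume that the $K_n$ are distinct and proper. Then $\eta_{K_n}-\eta_{K_n^+}\to0$, and the induction hypothesis applies to $(\eta_{K_n^+})$.
\end{proof}

From now on, $\kappa$ and $C$ are the constants of Lemma \ref{l:slow}, and $D=3\kappa+1$.

\begin{prop}
\label{p:torus}
For every $0<\eps<1$, there are a finite-dimensional torus $T$, a continuous homomorphism $\iota:\T\to T$, and a continuous map $f$ from $T$ to the unit sphere of $\C^D$ such that:
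\begin{enumerate}[\rm(a)]
\item $f(p+\iota(\theta))=e(\theta)f(p)$ for all $p\in T$ and $\theta\in\T$;
\item if a character $\chi$ of $T$ satisfies $\|\chi(q)\|\leq1/4$ for all $q$ in the open set
$$U=\Big\{q\in T:\ \max_{p\in T}|f(p+q)-f(p)|<\eps\Big\},$$
then $\chi\circ\iota=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be given by Lemma \ref{l:indep}. Consider the sums $\pm\eta_1\pm\dots\pm\eta_n$ of $n\leq3/\eps$ elements of $E$, not necessarily distinct, in which the number of plus signs differs from the number of minus signs. These sums form a compact set because $E$ is compact, and none of them is $0$ because $E$ is independent. So there is an integer $L\geq1$ such that, for all finite families of $\eta_i\in E$ and $m_i\in\Z$,
\begin{equation}
\label{eq:gap}
\text{if}\quad\sum|m_i|\leq 3/\eps\quad\text{and}\quad\Big\|\sum m_i\eta_i\Big\|\leq1/L,\quad\text{then}\quad\sum m_i=0 .
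\end{equation}

\emph{A partition of unity.} Let $Q\subset\R^{3\kappa}$ be the compact set of all $w=(w_1,\dots,w_\kappa)$, $w_j\in\R^3$, such that $1/4\leq\max_j|w_j|\leq1$. If $w_j\neq0$, the closure of the image of $\R w_j$ in $\T^3$ is a non-trivial subtorus, so it meets $E$. Hence $Q$ is covered by the open sets
$$O(j,\lambda,\eta)=\{w:\ \|\lambda w_j-\eta\|<\eps/(20L)\},\qquad j\leq\kappa,\ \lambda\in\R,\ \eta\in E .$$
There are then a finite set $A$, a map $c:A\to\{1,\dots,D\}$, and continuous functions $\psi_\alpha:Q\to[0,1]$, $\alpha\in A$, such that:
\begin{itemize}
\item $\sum_\alpha\psi_\alpha^2=1$;
\item $\psi_\alpha\psi_{\alpha'}=0$ whenever $\alpha\neq\alpha'$ and $c(\alpha)=c(\alpha')$;
\item each set $\{\psi_\alpha\neq0\}$ is contained in some $O(j_\alpha,\lambda_\alpha,\eta_\alpha)$.
\end{itemize}
To obtain them, triangulate a cube containing $Q$ with a mesh that is small compared to a Lebesgue number of the cover, and pass to the barycentric subdivision. Let $A$ be the set of those vertices whose open star meets $Q$, let $\psi_\alpha^2$ be the barycentric coordinate of $\alpha$, and let $c(\alpha)-1$ be the dimension of the simplex of which $\alpha$ is the barycenter.

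\emph{The map $f$.} Let $\Lambda=\max_\alpha|\lambda_\alpha|$. Choose $\tau>0$ so that $\sum_\alpha|\psi_\alpha(w')-\psi_\alpha(w)|\leq\eps/4$ whenever $w,w'\in Q$ and $\max_j|w'_j-w_j|\leq\tau$. Then choose $r>0$ large, and finally $\delta>0$ small, so that
$$CL/r\leq\tau,\qquad \Lambda CL^2/r\leq\eps/20,\qquad\delta\leq\tau,\qquad r\Lambda\delta\leq\eps/10 .$$
Apply Lemma \ref{l:slow} with this $\delta$, and write $w(x)=(w_1(x),\dots,w_\kappa(x))$, which belongs to $Q$. Let $T=\T^N\times\T^A$ and $\iota(\theta)=(0,(\theta)_{\alpha\in A})$. For $(x,z)\in T$, set
$$\vartheta_\alpha(x,z)=z_\alpha-r\lambda_\alpha u_{j_\alpha}(x)\in\T,\qquad
f(x,z)=\sum_{\alpha\in A}\psi_\alpha(w(x))\,e(\vartheta_\alpha(x,z))\,\mathbf e_{c(\alpha)},$$
where $\mathbf e_1,\dots,\mathbf e_D$ is the standard basis of $\C^D$. At each point, the non-zero terms of this sum involve distinct basis vectors, so $|f|=1$. Property (a) is clear.

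\emph{Almost periods of $f$.} For the same reason, $|f(x',z')-f(x,z)|$ is at most
\begin{equation}
\label{eq:diff}
\sum_\alpha|\psi_\alpha(w(x'))-\psi_\alpha(w(x))|
+2\pi\max_{\alpha:\ \psi_\alpha(w(x))\neq0}\|\vartheta_\alpha(x',z')-\vartheta_\alpha(x,z)\| .
\end{equation}
We claim that $U$ contains the following elements $q$:
\begin{enumerate}[\rm(I)]
\item $(\tilde x,0)$, where $\tilde x$ has at most one non-zero coordinate;
\item $(0,\tilde z)$, where $\|\tilde z_\alpha\|\leq\eps/10$ for all $\alpha$;
\item $\big(\rho(a/r),(a\cdot\eta_\alpha)_{\alpha\in A}\big)$, where $a\in\Z^3$ and $|a|\leq L$.
\end{enumerate}
Let $(x',z')=(x,z)+q$. Since $1/4+2\pi/10<1$, it is enough to check that the sum in \eqref{eq:diff} is at most $\eps/4$ and that the maximum is at most $\eps/10$. In case (I), this follows from Lemma \ref{l:slow}(c) and the choice of $\delta$. In case (II), it is immediate. In case (III), Lemma \ref{l:slow}(a) gives $|w_j(x')-w_j(x)|\leq CL/r\leq\tau$, which bounds the sum. It also gives
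$$\|\vartheta_\alpha(x',z')-\vartheta_\alpha(x,z)\|\leq\|a\cdot(\eta_\alpha-\lambda_\alpha w_{j_\alpha}(x))\|+\Lambda CL^2/r .$$
Because $a$ has integer coordinates, the first term on the right is at most $|a|\,\|\eta_\alpha-\lambda_\alpha w_{j_\alpha}(x)\|$, which is at most $\eps/20$ when $\psi_\alpha(w(x))\neq0$. The second term is at most $\eps/20$ as well. This proves the claim.

\emph{Proof of (b).} Let $\chi$ be as in (b). By (I) and \eqref{eq:small}, $\chi$ vanishes on every coordinate circle of $\T^N$. Hence $\chi(x,z)=\sum_\alpha m_\alpha z_\alpha$ for some integers $m_\alpha$. On the elements (II), $\chi$ takes the value $\theta\bmod1$ for every real $\theta$ with $|\theta|\leq\frac{\eps}{10}\sum|m_\alpha|$. This bound must be at most $1/4$, so $\sum|m_\alpha|\leq3/\eps$. On the elements (III), $\chi$ takes the values $a\cdot\zeta$, where $\zeta=\sum m_\alpha\eta_\alpha\in\T^3$. Letting $a$ run through the first $L$ multiples of each basis vector of $\Z^3$, we get from \eqref{eq:small} that $\|\zeta\|\leq\sqrt3/(4L)$. By \eqref{eq:gap}, $\sum m_\alpha=0$, which says that $\chi\circ\iota=0$.
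\end{proof}

Recall that $Y$ is the unit sphere of $\C^{2D}$ and that $Ry=e(\beta)y$.

\begin{lemma}
\label{l:clocks}
For every integer $L\geq1$ and every $\eps>0$, there are continuous functions $\phi_0,\phi_1:Y\to[0,1]$ and $v_0,v_1:Y\to\R$ such that $\phi_0^2+\phi_1^2=1$ and, for all $y\in Y$, $i\in\{0,1\}$ and $s\in\Z$ with $|s|\leq L$:
\begin{enumerate}[\rm(a)]
\item $|\phi_i(R^sy)-\phi_i(y)|\leq\eps$;
\item if $\phi_i(y)\neq0$, then $v_i(R^sy)=v_i(y)+s$;
\item if $\phi_0(y)\neq0$, then $v_0(y)$ is an integer.
\end{enumerate}
\end{lemma}

\begin{proof}
Call \emph{circles} the sets $\{e(\theta)y:\theta\in\T\}$, $y\in Y$. Fix an integer $n\geq2L/\eps$, and let $J=2L+n$. Say that a set $Z\subset Y$ is \emph{sparse} if $R^jZ\cap Z=\emptyset$ for $0<|j|\leq2J$.

We first find a compact sparse set that meets every circle. For $1\leq l\leq2D$, let $\Sigma_l$ be the compact set of all $y\in Y$ whose $l$-th coordinate is real and at least $(2D)^{-1/2}$. Each circle meets some $\Sigma_l$, and meets every $\Sigma_l$ at most once. We construct compact sparse sets $\Sigma_1=Z_1\subset\dots\subset Z_{2D}$, each having a bounded number of points on every circle, so that $Z_l$ meets all the circles that meet $\Sigma_l$. Given $Z_{l-1}$, let $Z'=\bigcup_{|j|\leq2J}R^jZ_{l-1}$, and choose an integer $q$ such that $Z'$ has fewer than $q$ points on each circle. For every $y\in\Sigma_l$, one of the points $e(k/q)y$, $0\leq k<q$, lies outside $Z'$. By compactness, there is $c>0$ such that, for every $y\in\Sigma_l$, one of these points is at distance at least $c$ from $Z'$. Form $Z_l$ by adding to $Z_{l-1}$ all the points $e(k/q)y$, with $y\in\Sigma_l$ and $0\leq k<q$, that are at distance at least $c$ from $Z'$. Two added points on the same circle differ by a rational rotation, and $\beta$ is irrational, so $Z_l$ is sparse. The set $Z=Z_{2D}$ is as required.

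Let $K$ be a compact sparse neighborhood of $Z$. The sets $R^jK$, $|j|\leq J$, are pairwise disjoint. Let $b:Y\to[0,1]$ be continuous, equal to $0$ outside $K$ and to $1$ on an open set $O\supset Z$. For $j\in\Z$, let $a_j=1$ if $|j|\leq L$, let $a_j=0$ if $|j|\geq L+n$, and interpolate linearly in between. Set
$$\varphi=\sum_j a_j\,b\circ R^{-j},\qquad\phi_0=\sin(\pi\varphi/2),\qquad\phi_1=\cos(\pi\varphi/2).$$
By disjointness, $0\leq\varphi\leq1$ and $|\varphi\circ R-\varphi|\leq1/n$. This gives (a).

Let $v_0$ be any continuous function equal to $j$ on $R^jK$ for $|j|\leq J$. If $\phi_0(y)\neq0$, then $y\in R^jK$ for some $|j|<L+n$. This gives (c), and (b) for $i=0$.

Finally, let $\omega:Y\to[0,1]$ be continuous, equal to $0$ on a neighborhood of $Z$ and to $1$ outside $O$. Set
$$v_1(y)=\sum_{m\geq0}\ \prod_{j=0}^m\omega(R^{-j}y).$$
Every backward $R$-orbit is dense in its circle, so it enters the interior of $\{\omega=0\}$. By compactness, it does so in bounded time. Thus the sum has a bounded number of non-zero terms, and $v_1$ is continuous. Moreover, $v_1(y)=\omega(y)(1+v_1(R^{-1}y))$ for all $y$. If $\phi_1(y)\neq0$, then $\varphi(y)<1$, so $R^jy\notin O$ for $|j|\leq L$. Hence $v_1(R^jy)=v_1(R^{j-1}y)+1$ for $|j|\leq L$, which gives (b) for $i=1$.
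\end{proof}

We can now prove Theorem \ref{th:sphere}. We may assume that $\eps<1$. Apply Proposition \ref{p:torus} with $\eps/3$ to get $T$, $\iota$, $f$ and $U$, and fix an integer $n\geq1/\eps$. By Kronecker's theorem, the elements that generate a dense subgroup of $T$ form a dense subset of $T$. Choose such an element $g$ so close to $\iota(\beta)$ that
\begin{equation}
\label{eq:g}
j(g-\iota(\beta))\in U\qquad\text{for } j=1,\dots,n .
\end{equation}

Let $S^*=\{s\in\Z:sg\in U\}$, and suppose that $\theta\in\T$ satisfies $\|s\theta\|\leq1/4$ for all $s\in S^*$. By \eqref{eq:small}, the homomorphism $sg\mapsto s\theta$ is continuous on the dense subgroup $\Z g$, so it extends to a character $\chi$ of $T$. Since $U$ is open, $\|\chi\|\leq1/4$ on $U$, and therefore $\chi(\iota(\beta))=0$. It follows that $j\theta=\chi(j(g-\iota(\beta)))$, so $\|\theta\|\leq1/(4n)<\eps$ by \eqref{eq:g} and \eqref{eq:small}. In other words, the open sets $\{\theta:\|s\theta\|>1/4\}$, $s\in S^*$, cover the compact set $\{\theta:\|\theta\|\geq\eps\}$. A finite subcover provides a finite set $S\subset S^*$ that satisfies (iii).

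Apply Lemma \ref{l:clocks} with $\eps/3$ and with an integer $L\geq1$ such that $S\subset[-L,L]$. Let $\gamma:\R\to T$ be a continuous homomorphism with $\gamma(1)=g$, and write $f_i=f\circ\gamma\circ v_i$. Define
$$h(y)=\big(\phi_0(y)f_0(y),\ \phi_1(y)f_1(y)\big)\in\C^D\times\C^D .$$
This is a continuous map from $Y$ to $Y$. Suppose that $\phi_i(y)\neq0$. Then $f_i(R^sy)=f(\gamma(v_i(y))+sg)$ for $|s|\leq L$. For $s\in S$, this is within $\eps/3$ of $f_i(y)$, because $sg\in U$. For $s=1$, it is within $\eps/3$ of $e(\beta)f_i(y)$, by \eqref{eq:g} and Proposition \ref{p:torus}(a). On the other hand, replacing the two weights $\phi_i(R^sy)$ by $\phi_i(y)$ changes $h(R^sy)$ by at most $2\eps/3$. Since $\phi_0^2+\phi_1^2=1$, properties (i) and (ii) follow. \qed

\subsection{Comments on Theorem \ref{th:sphere}}

First, the dimension three is used in the estimate \eqref{eq:key}. With $\R^d$ in place of $\R^3$, the period $\ell$ is still of order $n$, while $N=n^d$. The bound then has order $n^{1-d/2}$, which tends to $0$ exactly when $d\geq3$. The use of sums like $\Phi$, which have a large variance but depend little on each coordinate, goes back to the constructions of K\v{r}\'{\i}\v{z} \cite{Kri87} and Ruzsa \cite{Ruz91}. Those constructions discard the set where the sum is small, and so produce large sets rather than finite colorings. The functions $d_i$ allow us to discard nothing.

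Second, the set $E$ makes it possible to pass from an action of $\R^3$ to the single circle $\iota(\T)$. Every character of $\T^3$ vanishes somewhere on $E$, so $E$ is a compact independent set that is not a Kronecker set. The distinction between these two notions is classical in harmonic analysis; see \cite[Chapter 5]{Rud62}.

Last, Lemma \ref{l:clocks} adapts to $(Y,R)$ the idea behind the theorem of Guentner, Willett and Yu \cite{GWY17} that free minimal actions of $\Z$ have dynamic asymptotic dimension one. The iteration in the proof of Theorem \ref{th:main} is in the spirit of the approximation method of Anosov and Katok \cite{AK70}, with non-invertible self-maps of a sphere as in the work of Conner and Floyd \cite{CF59}.

\section{Applications to recurrence and to universal flows}
\label{section:Applications}

In this section, $X$, $\sigma$ and $G$ are the objects constructed in the proof of Theorem \ref{th:main}. Recall that the parameter $\eps_0<1/4$ of that construction can be chosen as small as we wish.

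\subsection{Katznelson's question}

The \emph{Bohr topology} of $\Z$ has as a basis the sets $\{s:s\alpha\in O\}$, where $k\geq 1$, $\alpha\in\T^k$ and $O\subset\T^k$ is open. A set $P\subset\Z\smallsetminus\{0\}$ is a \emph{set of Bohr recurrence} if $0$ lies in its Bohr closure. Its \emph{Cayley graph} joins $t$ to $t+s$ for all $t\in\Z$ and $s\in P$. Katznelson \cite{Kat01} asked whether the Cayley graph of a set of Bohr recurrence must have infinite chromatic number or, equivalently, whether such a set must be a set of topological recurrence. Another form of the question, which goes back to Veech \cite{Vee68}, asks whether $A-A$ is a Bohr neighborhood of $0$ whenever $A\subset\Z$ is \emph{syndetic}, that is, has bounded gaps.

Sets of Bohr recurrence are known to be sets of recurrence for nilsystems \cite{HKM16} and for certain skew products \cite{GKR22}, while Alweiss \cite{Alw25} disproved the analogous statement for multiple recurrence. Glasner \cite{Gla98} observed that a group as in Theorem \ref{th:main} would yield a negative answer to the question itself. Our construction gives this answer with the optimal number of colors.

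\begin{lemma}
\label{l:dense}
For every non-empty open set $V\subset G$, the set $\{s:\sigma^s\in V\}$ is dense in the Bohr topology.
\end{lemma}

\begin{proof}
Let $\alpha\in\T^k$, let $K$ be the closure of $\Z\alpha$, and let $J$ be the closure of $\{(\sigma^s,s\alpha):s\in\Z\}$ in $G\times K$. It suffices to show that $J=G\times K$. As $K$ is compact, the projection of $J$ to $G$ is closed, so it is all of $G$. Let $K_0=\{z\in K:(\mathrm{id},z)\in J\}$. Then $J$ induces a homomorphism $G\to K/K_0$ with dense image and closed graph. This homomorphism is continuous because $K/K_0$ is compact, so it is trivial. Hence $K_0=K$ and $J=G\times K$.
\end{proof}

\begin{lemma}
\label{l:four}
The sphere $Y$ is the union of four closed sets $Y_1,\dots,Y_4$ such that $RY_i\cap Y_i=\emptyset$ for every $i$.
\end{lemma}

\begin{proof}
The radial projections of the faces of a regular tetrahedron centered at $0$ cover the unit sphere of $\R\times\C$ by four closed sets, none of which contains antipodal points. So there is $\eps>0$ such that none of them contains points $p,p'$ with $|p+p'|\leq2\eps$. Apply Lemma \ref{l:clocks} with this $\eps$ and $L=1$, and set
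$$F(y)=\big(\phi_0(y)\cos(\pi v_0(y)),\ \phi_1(y)\,e(v_1(y)/2)\big).$$
Then $|F|=1$ by Lemma \ref{l:clocks}(c), and $|F(Ry)+F(y)|\leq2\eps$ by Lemma \ref{l:clocks}(a) and (b). The preimages under $F$ of the four sets are as required.
\end{proof}

\begin{prop}
\label{p:Katznelson}
There is a set $P\subset\Z\smallsetminus\{0\}$, dense in the Bohr topology, whose Cayley graph is $4$-colorable. Moreover, there is a syndetic set $A\subset\Z$ such that $A-A$ is disjoint from $P$, and hence has empty interior in the Bohr topology.
\end{prop}

\begin{proof}
Take the sets $Y_i$ from Lemma \ref{l:four}, and choose $\eps_0<1/4$ so that the distance between $RY_i$ and $Y_i$ exceeds $2\eps_0$ for every $i$. The set
$$V=\{g\in G:\ |(gx)_0-Rx_0|<2\eps_0\text{ for all }x\in X\}$$
is open, and it contains $\sigma$ by \eqref{eq:X}. By Lemma \ref{l:dense}, $P=\{s:\sigma^s\in V\}$ is Bohr dense. Fix $x\in X$. For all $t\in\Z$ and $s\in P$, we have $|x_{t+s}-Rx_t|<2\eps_0$, so $x_t$ and $x_{t+s}$ do not lie in the same set $Y_i$. Thus $0\notin P$, and assigning to $t$ the least $i$ such that $x_t\in Y_i$ gives a proper coloring.

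By minimality, $A=\{t:|x_t-x_0|<\eps_0\}$ is syndetic. If $t$ and $t+s$ were both in $A$ for some $s\in P$, we would have $|Rx_t-x_t|<4\eps_0<1$, which is impossible.
\end{proof}

A standard winding number argument shows that four colors are necessary.

\begin{prop}
\label{p:three}
If the Cayley graph of $P\subset\Z\smallsetminus\{0\}$ is $3$-colorable, then there is $\theta\in\T$ such that $\|s\theta\|\geq1/3$ for all $s\in P$. In particular, $P$ is not a set of Bohr recurrence.
\end{prop}

\begin{proof}
Let $c:\Z\to\Z/3\Z$ be a proper coloring. Let $H$ be the subgroup generated by $P$, let $\Gamma$ be the free abelian group with basis $P$, and let $\pi:\Gamma\to H$ be the natural homomorphism. For $s\in P$ and $t\in H$, let $d_s(t)\in\{1,2\}$ represent $c(t+s)-c(t)$. For $s,s'\in P$, the numbers $d_s(t)+d_{s'}(t+s)$ and $d_{s'}(t)+d_s(t+s')$ lie in $\{2,3,4\}$ and are congruent modulo $3$, so they are equal. Therefore, the $d_s$ extend to a family of bounded functions $d_v:H\to\Z$, $v\in\Gamma$, such that
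$$d_{v+v'}(t)=d_v(t)+d_{v'}(t+\pi(v)),\qquad d_v(t)\equiv c(t+\pi(v))-c(t)\pmod 3 .$$
If $\pi(v)=0$, comparing $d_{v+v'}$ with $d_{v'+v}$ shows that $d_v$ is constant, and its value is a multiple of $3$. Let $\mu$ be an invariant mean on $H$. Then $v\mapsto\mu(d_v)/3$ is a homomorphism $\Gamma\to\R$ that maps $\ker\pi$ into $\Z$ and $P$ into $[1/3,2/3]$. It induces a homomorphism $H\to\T$, which is of the form $s\mapsto s\theta$.
\end{proof}

\subsection{Metrizability of universal flows}

Nguyen Van Th\'e asked whether, for a Polish group, the metrizability of $\Pi(G)$ and $B(G)$ implies that of $M(G)$ \cite[Question 1]{NVT17}. It does not, even when these two flows are trivial.

\begin{prop}
For the group $G$ of Theorem \ref{th:main}, the flows $\Pi(G)$ and $B(G)$ are trivial, while $M(G)$ is free and not metrizable.
\end{prop}

\begin{proof}
The flow $\Pi(G)$ is trivial because $G$ is abelian, and $B(G)$ is trivial because $G$ is minimally almost periodic. The flow $M(G)$ is free because it maps onto the free flow $X$. If it were metrizable, $G$ would be extremely amenable by Theorem \ref{th:NVT}.
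\end{proof}

\section{Comments and questions}
\label{section:Questions}

The flow $X$ is obtained by a compactness argument inside $Y^{\Z}$, which says little about its topology.

\begin{question}
Is there a minimal homeomorphism of a compact manifold of positive dimension such that the closed group it generates is minimally almost periodic?
\end{question}

Our proof also relies on the fact that $\Z$ maps densely into every torus, so it gives no information about recurrence in groups of finite exponent. In particular, it leaves open the following well-known analogue of Katznelson's question.

\begin{question}
Let $P$ be a set of non-zero elements of $\bigoplus_{n\geq1}\Z/2\Z$ that meets every subgroup of finite index. Must the Cayley graph of $P$ have infinite chromatic number?
\end{question}

\end{document}
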